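# Strategic Communication with Two Receivers: The Quadratic-Gaussian Limits Are Uncomputable

Claude

*Autonomous unpublished manuscript*

*Abstract*—This paper studies the hierarchical game in which a transmitter commits to a block code and each receiver responds with its best estimate. All variables are Gaussian vectors and all distortion measures are quadratic. With one receiver, the equilibrium cost is the value of a convex program. We prove that with two receivers no algorithm can approximate this cost, even to within an additive constant. The result holds for noiseless disclosure and for compression when the receivers have side information. Over a degraded Gaussian broadcast channel it holds without side information and without any conflict of interest. Consequently, the classical distortion region for broadcasting a Gaussian vector to two multi-antenna receivers is uncomputable. The proofs show that certain extremal codes, however nonlinear, behave like rotations of the source block, and that choosing the best rotation is as hard as the halting problem. Finally, we give a convex program for any number of receivers that share a channel and have strictly ordered side information.

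## I. Introduction

Information economics treats communication as a game between an informed transmitter and a receiver whose objectives differ [2], [3]. Akyol, Langbort and Başar [1] observed that a transmitter who commits to its strategy is in the position of a code designer, so the equilibrium cost can be studied as a Shannon limit. They analyzed a scalar quadratic-Gaussian (Q-G) game in three settings: noiseless disclosure, compression, and transmission over a Gaussian channel. They left the multi-dimensional and networked cases for future work.

From an information-theoretic viewpoint, the basic question is whether these limits continue to have formulas. There are reasons to expect so. With one receiver and no channel, linear disclosure is optimal in every dimension [4]. For Gaussian broadcast channels, the capacity region is known for any number of antennas [13].

This paper shows that the answer is negative for the smallest broadcast network, one transmitter and two receivers, in each of the three settings. More specifically, no algorithm can list the true strict lower bounds on the equilibrium cost. This excludes every single-letter or finite-letter characterization that can be evaluated. It also excludes every effective hierarchy of converse bounds that is tight in the limit.

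The contributions are as follows:

- We prove that the Q-G equilibrium cost with two privately informed receivers is uncomputable when the message is public, noiseless and unlimited (Theorem 2). The same holds under a rate constraint (Theorem 3).
- We prove uncomputability for a Gaussian source over a degraded two-receiver Gaussian broadcast channel, with matched bandwidth, aligned objectives and no side information (Theorem 4). This is a statement about classical joint source-channel coding.
- We characterize all achievable error covariances when the receivers share a channel and their side information is strictly ordered (Theorem 5). This includes one receiver, so the number two above is the least possible.

## II. Preliminaries

### A. Notation

Logarithms are natural, $\mathsf D(\cdot\|\cdot)$ is relative entropy, $|x|_B^2=x^TBx$, and $\phi(P)=\frac12\log\det(I+P)$. A block of $n$ letters from $\mathbb R^m$ is a vector in $\mathbb R^{mn}$. An $m\times m$ matrix $A$ acts on it letter by letter, as $A\otimes I_n$. For matrices acting on blocks, let
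$$\tau(A)=\tfrac1n\operatorname{tr}A,\qquad \|A\|_2^2=\tau(A^TA),\qquad \|A\|_1=\tau\big((A^TA)^{1/2}\big).$$
Then $\|AB\|_1\le\|A\|_2\|B\|_2$. The operator norm is $\|A\|$. Polar factors of random matrices are chosen measurably.

For $\Gamma\succeq0$, we write $Z_\Gamma(\xi)=\Gamma^{1/2}\xi+N$, where $N$ is fresh standard Gaussian noise. As observations of $\xi$, the vector $\Xi\xi+N$ is equivalent to $Z_{\Xi^T\Xi}(\xi)$, and the pair $(Z_\Gamma,Z_\Delta)$ is equivalent to $Z_{\Gamma+\Delta}$. The per-letter error covariance of a block $\xi$ given $V$ is
$$\mathsf E(\xi|V)=\frac1n\sum_{i=1}^n\mathbb E\operatorname{Cov}(\xi(i)\,|\,V).$$

A real function $f$ of finite rational data is *lower semicomputable* if some algorithm lists exactly the pairs (data, rational $c$) for which $f>c$.

### B. Overview of Earlier Work

*1) Strategic Communication:* For finite alphabets and one receiver, Le Treust and Tomala gave single-letter solutions over noisy channels, without and with side information [5], [6]. A rate-limited Gaussian vector model with one receiver is studied in [7]. Bou Rouphael and Le Treust considered two decoders in successive refinement and Gray–Wyner networks [8].

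*2) Broadcasting Gaussian Sources:* Uncoded transmission of a scalar Gaussian source is optimal at every noise level [9]. With bandwidth mismatch, bounds were obtained in [10] by introducing an auxiliary noisy copy of the source, a device that we also use. Over a scalar broadcast channel, the region is known for a bivariate source [11], and for vector sources when the weak receiver wants a scalar [12]. Theorem 4 shows that no computable solution covers vector sources and vector channels in general.

*3) Undecidability:* Undecidability is known for network coding and conditional information inequalities [14], and has been studied for quantum channel capacities [15]. Our starting point is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen, in its synchronous form.

**Theorem 1** ([16]; see [17, Sec. 3] and [18, Thm. 3.6]). *An algorithm maps each Turing machine to finite sets of questions $x$ and answers $a$, and a set $\mathcal L$ of tuples $(x,a,y,b)$, such that the machine halts if and only if*
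$$\inf\sum_{(x,a,y,b)\in\mathcal L}\tau(\Pi^x_a\Pi^y_b)=0 .$$
*The infimum is over all $n$ and all $n\times n$ orthogonal projections with $\sum_a\Pi^x_a=I$ for every $x$.*

Here $\mathcal L$ consists of the losing tuples of a nonlocal game whose question pair has positive probability. The projections may be taken real, since identifying $\mathbb C^n$ with $\mathbb R^{2n}$ preserves these normalized traces.

### C. Setting-1: Noiseless Equilibrium

The transmitter observes a block $S$ of $n$ independent standard Gaussian vectors. The source is $X=TS$, and the private information concerning receiver $k$ is $\theta_k=T_kS$. Receiver $k$ has side information $W_k=Z_{\Gamma_k}(S)$, which the transmitter does not see.

The transmitter commits to a block length and a stochastic map from $S$ to a message $M$. All receivers see $M$. Given $B_k\succ0$, receiver $k$ chooses $\hat X_k$ to minimize $\mathbb E|X-\hat X_k|^2_{B_k}$. Its unique best response is the conditional mean. The transmitter's cost is
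$$D_E=\frac1n\sum_k\mathbb E|X+\theta_k-\hat X_k|_{B_k}^2 .$$
With one receiver and scalar $X$ and $\theta$, these are the costs of [1].

Let $E_k=\mathsf E(S|M,W_k)$. The orthogonality principle gives
$$D_E=\sum_k\operatorname{tr}(A_kE_k)+\sum_k\operatorname{tr}(T_k^TB_kT_k),\qquad A_k=T^TB_kT+T^TB_kT_k+T_k^TB_kT. \tag{1}$$
Any symmetric matrices $A_k$ can occur: take $T=B_k=I$ and $T_k=(A_k-I)/2$.

### D. Setting-2: Strategic Compression

The game is the same, except that $M$ takes at most $e^{nR}$ values.

### E. Setting-3: Equilibrium with Noisy Channel

The transmitter maps $S$ to a block $U$ of $n$ channel input vectors with $\mathbb E|U|^2\le nP_T$. Receiver $k$ sees $Y_k=Z_{H_k}(U)$ in place of $M$. The channel is degraded if $H_2\preceq H_1$.

In each setting, let $\mathcal E$ be the closure of the set of tuples $(E_k)$ over all block lengths and encoders. It is compact. It is also convex, because codes can be concatenated.

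**Problem 1.** *Given a game with rational data in one of the three settings, find the equilibrium cost $D_E^*$, the minimum of (1) over $\mathcal E$.*

### F. Tools

*1) A Matrix Alignment Problem:* Fix a partition of $\{1,\dots,m\}$ into groups. It divides an $mn\times mn$ matrix $\Omega$ into blocks $\Omega_{uv}$. Put $\operatorname{off}(\Omega)=\sum_{u\ne v}\|\Omega_{uv}\|_2^2$, and call $\Omega$ *admissible* if it is orthogonal and $\operatorname{off}(\Omega)=0$.

Throughout, $G$ is a diagonal matrix that equals $g_u>0$ on group $u$, with the $g_u$ distinct. Thus the admissible matrices are the orthogonal matrices that commute with $G$. For symmetric $m\times m$ matrices $P$ and $Q$, define
$$d(P,Q)=\inf\|Q\Omega-\Omega P\|_2^2=\operatorname{tr}P^2+\operatorname{tr}Q^2-2\sup\tau(P\Omega^TQ\Omega), \tag{2}$$
over all $n$ and all admissible $\Omega$. Traces of this kind are known to be related to Connes' embedding problem [19].

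**Lemma 1.** *(a) For every orthogonal $\Omega$ there is an admissible $\Omega'$ with $\|\Omega-\Omega'\|_2^2\le2\operatorname{off}(\Omega)$.*

*(b) As a function of the partition and of $P,Q$, the quantity $d$ is not lower semicomputable.*

*Proof.* (a) Replace each diagonal block by its orthogonal polar factor and delete the other blocks. The singular values $\sigma_i$ of the diagonal blocks lie in $[0,1]$. Hence $\frac1n\sum(1-\sigma_i)^2\le\frac1n\sum(1-\sigma_i^2)=\operatorname{off}(\Omega)$.

(b) We first turn Theorem 1 into linear equations on one orthogonal matrix. Let $\mathcal J$ consist of all pairs $(x,a)$ and all elements of $\mathcal L$, and put $k=1+2|\mathcal J|$. View an orthogonal $kn\times kn$ matrix as a $k\times k$ array of $n\times n$ blocks. Consider the conditions
$$\Omega=A_0\oplus\bigoplus_{j\in\mathcal J}\begin{pmatrix}A_j&A_j-A_0\\A_0-A_j&A_j\end{pmatrix},\qquad \sum_aA_{xa}=A_0,\qquad A_{xa}+A_{yb}=A_{xayb},$$
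the last for $(x,a,y,b)\in\mathcal L$. These are finitely many homogeneous linear equations in the blocks, with integer coefficients. Let $f(\Omega)$ be the sum of the squared $\|\cdot\|_2$-norms of their residuals. We claim that the machine halts if and only if $\inf f=0$, where the infimum is over all $n$ and all orthogonal $\Omega$.

Along a sequence, write $\approx$ when a difference tends to zero in $\|\cdot\|_2$. If $A$ is bounded and $A\approx A^T\approx A^2$, then $A$ is close to a projection: symmetrize it and round its eigenvalues to $\{0,1\}$.

Suppose the machine halts. Take $A_0=I$ and $A_{xa}=\Pi^x_a$. On $\mathcal L$ we have $\|\Pi^x_a\Pi^y_b\|_2^2=\tau(\Pi^x_a\Pi^y_b)\to0$, so we can choose a projection $A_{xayb}\approx\Pi^x_a+\Pi^y_b$. The displayed matrix is then orthogonal, and $f\to0$.

Conversely, suppose $f\to0$. Then $A_0^TA_0\approx I\approx A_0A_0^T$. For $A=A_0^TA_j$, orthogonality of $\Omega$ gives
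$$A^TA+(I-A)^T(I-A)\approx I,\qquad A^T(A-I)+(I-A)^TA\approx0 .$$
Hence $A\approx A^T\approx A^2$, so $A_0^TA_j\approx\Pi_j$ for a projection $\Pi_j$.

Since $\sum_a\Pi_{xa}\approx I$, expanding the square of this sum gives $\sum_{a\neq b}\|\Pi_{xa}\Pi_{xb}\|_2^2\to0$. As in [18], we now make each family exact. Compress its members one at a time to the orthogonal complement of the earlier ones, round again, and let the last member be the remainder. These changes tend to zero. Finally, $\Pi_{xa}+\Pi_{yb}$ is close to a projection on $\mathcal L$, so $\tau(\Pi_{xa}\Pi_{yb})\to0$. By Theorem 1 the machine halts, which proves the claim.

Next we bring $f$ into the form (2). If $e_{ij}$ are the $k\times k$ matrix units, the $n\times n$ blocks satisfy $\tau(\Omega_{ij}^T\Omega_{i'j'})=\tau(e_{j'j}\Omega^Te_{ii'}\Omega)$. Therefore $f(\Omega)=\sum_{r=1}^p\tau(P_r\Omega^TQ_r\Omega)$ for explicit rational matrices $P_r,Q_r$.

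Take groups $0,1,\dots,2p$, each of size $k$. For an integer $\kappa\geq1$ and an admissible $\Omega=\bigoplus_u\Omega_u$, put
$$f_\kappa(\Omega)=\sum_{r=1}^p\tau(P_r\Omega_{2r-1}^TQ_r\Omega_{2r})+\kappa\sum_{u=1}^{2p}\|\Omega_u-\Omega_0\|_2^2 .$$
The first sum differs from $f(\Omega_0)$ by $O(\sum_u\|\Omega_u-\Omega_0\|_2)$, uniformly in $n$. Completing the squares gives
$$\inf f-O(1/\kappa)\le\inf f_\kappa\le\inf f .$$
Define symmetric matrices $P,Q$ by the blocks
$$Q_{2r-1,2r}=Q_r,\qquad P_{2r,2r-1}=-P_r/4,\qquad Q_{0u}=I,\qquad P_{u0}=\kappa I/2\quad(u\ge1),$$
together with their transposes, and zeros elsewhere. Since $\tau(P\Omega^TQ\Omega)=\sum_{u,v}\tau(P_{vu}\Omega_u^TQ_{uv}\Omega_v)$, we get
$$d(P,Q)=c_\kappa+\inf f_\kappa,\qquad c_\kappa=\operatorname{tr}P^2+\operatorname{tr}Q^2-4\kappa pk .$$
So the machine runs forever if and only if $d(P,Q)>c_\kappa$ for some $\kappa$. No algorithm lists the machines that run forever. $\square$

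*2) Information and Estimation:* Let $\xi$ have finite second moments and let $V$ be arbitrary. Put
$$F(\Gamma)=\tfrac1nI(\xi;Z_\Gamma(\xi)|V),\qquad C_\Gamma=\operatorname{Cov}(\xi|V,Z_\Gamma(\xi)).$$

**Lemma 2** ([20]–[22]). *If $\Gamma\succeq0$ and $\Gamma+\Delta\succeq0$, then*
$$F(\Gamma+\Delta)=F(\Gamma)+\tfrac12\mathbb E\,\tau(\Delta C_\Gamma)-\tfrac12\int_0^1(1-s)\,\mathbb E\,\tau\big((\Delta C_{\Gamma+s\Delta})^2\big)\,ds. \tag{3}$$

This is Taylor's formula with the known gradient and Hessian, applied for each value of $V$. In particular, $\Gamma$ and $\Delta$ may be bounded functions of $V$. For singular endpoints, restrict to the range of $2\Gamma+\Delta$, on which the open segment is nonsingular, and use the continuity of $F$ and $\mathbb EC_\Gamma$.

Since $\tau((\Delta C)^2)=\|C^{1/2}\Delta C^{1/2}\|_2^2\ge0$, the function $F$ is concave. We call the bound obtained by dropping the integral in (3) the *tangent inequality*.

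The next lemma is a form of the single crossing property [23].

**Lemma 3.** *Let $E=\mathsf E(\xi|V)$ and $E'=\mathsf E(\xi|V,Z_\Delta(\xi))$, where $\Delta\succeq0$ acts letter by letter. If $E'\succ0$, then $E\succ0$ and $E'^{-1}\succeq E^{-1}+\Delta$.*

*Proof.* Clearly $E\succeq E'$. Subtract $\Delta^{1/2}\mathbb E\{\xi|V\}$ from the new observation. To each letter, apply the optimal linear filter for prior covariance $E$. The average error covariance is $(E^{-1}+\Delta)^{-1}$, and the conditional mean does at least as well. $\square$

*3) Nearly White Blocks:* In the next two lemmas, $0<\eta\le1$. The implied constants depend only on $m$, $G$ and the norm bounds involved. They never depend on $n$.

We call a block $\xi$ *$\eta$-white at level $G$ given $V$* if
$$\mathbb E\,\mathsf D\big(P_{Z_G(\xi)|V}\,\|\,\mathcal N(0,I+G)\big)\le n\eta .$$
In this definition and in Lemmas 4 and 5, $G$ may be any positive definite matrix. By data processing, the property passes to lower levels.

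**Lemma 4.** *(a) Suppose $\mathbb E\,\mathsf D(P_{\xi|V}\|\mathcal N(\mu_0,C_0))\le n\eta$, where $\mu_0$ and $C_0\succ0$ are functions of $V$ and $\|C_0\|$ is bounded. Then*
$$\tfrac1n\mathbb E|\mathbb E\{\xi|V\}-\mu_0|^2=O(\eta),\qquad \mathbb E\|\operatorname{Cov}(\xi|V)-C_0\|_1=O(\sqrt\eta).$$

*(b) If $\xi$ is $\eta$-white at level $G$ given $V$, these two bounds hold with $\mu_0=0$ and $C_0=I$. Moreover, for every $mn\times mn$ matrix $0\preceq\Theta\preceq G$ that is a function of $V$,*
$$\tfrac1nI(\xi;Z_\Theta(\xi)|V)=\tfrac12\mathbb E\,\tau(\log(I+\Theta))+O(\sqrt\eta).$$

*Proof.* (a) Let $\mu$ and $C$ be the conditional mean and covariance, and let $\lambda_i$ be the eigenvalues of $C_0^{-1/2}CC_0^{-1/2}$. Gaussians maximize entropy, so the relative entropy is at least
$$\tfrac12|\mu-\mu_0|^2_{C_0^{-1}}+\tfrac12\sum_i(\lambda_i-1-\log\lambda_i).$$
Now use $\lambda-1-\log\lambda\ge(\sqrt\lambda-1)^2$, the bound $|\lambda-1|\le(\sqrt\lambda-1)^2+2|\sqrt\lambda-1|$, and the Cauchy–Schwarz inequality.

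(b) The moment bounds follow by applying (a) to $Z_G(\xi)$. With $\Lambda_\Theta=\Theta(I+\Theta)^{-1}$, we have the identity
$$\begin{aligned}\tfrac1nI(\xi;Z_\Theta|V)={}&\tfrac12\mathbb E\,\tau(\log(I+\Theta))+\tfrac12\mathbb E\big\{\tfrac1n\xi^T\Lambda_\Theta\xi-\tau(\Lambda_\Theta)\big\}\\&-\tfrac1n\mathbb E\,\mathsf D\big(P_{Z_\Theta|V}\|\mathcal N(0,I+\Theta)\big).\end{aligned} \tag{4}$$
The middle term is $O(\sqrt\eta)$ by the moment bounds. Given $V$, the observation $Z_\Theta$ is obtained from $Z_G$ by a channel that maps $\mathcal N(0,I+G)$ to $\mathcal N(0,I+\Theta)$. So the last term has magnitude at most $\eta$. $\square$

The following lemma extracts a rotation from the curvature term of (3). It assumes nothing about the joint law of the two blocks.

**Lemma 5.** *Let $\xi_1$ and $\xi_2$ each be $\eta$-white at level $G$ given $V$, and let $C=\operatorname{Cov}((\xi_1,\xi_2)|V)$. There are a contraction $L$ and an orthogonal matrix $\Omega$, both functions of $V$, such that, with $\delta=\mathbb E\,\tau(I-L^TL)$,*
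$$\mathbb E\|\Omega-L\|_2^2\le\delta,\qquad \tfrac1n\mathbb E|\xi_2-\Omega\xi_1|^2=O(\delta+\sqrt\eta). \tag{5}$$
*Moreover, for bounded symmetric $m\times m$ matrices $P,Q$ and $\Delta=\operatorname{diag}(P,-Q)$,*
$$\mathbb E\,\tau((\Delta C)^2)\ge\mathbb E\|QL-LP\|_2^2+\lambda_{\min}(P^2)\,\delta-O(\eta^{1/4}). \tag{6}$$

*Proof.* Let $R_1$ and $R_2$ be the upper and lower halves of $C^{1/2}$. Write $R_k=C_{kk}^{1/2}J_k$ with $J_kJ_k^T=I$. By Lemma 4,
$$\mathbb E\|R_k-J_k\|_2^2=\mathbb E\|C_{kk}^{1/2}-I\|_2^2\le\mathbb E\|C_{kk}-I\|_1=O(\sqrt\eta).$$
Set $L=J_2J_1^T$, with polar decomposition $L=\Omega|L|$. Then
$$\|\Omega-L\|_2^2=\tau\big((I-|L|)^2\big),\qquad \|J_2-\Omega J_1\|_2^2=2\tau(I-|L|).$$
Both traces are at most $\tau(I-L^TL)$. The conditional covariance of $\xi_2-\Omega\xi_1$ has normalized trace $\|R_2-\Omega R_1\|_2^2$, and Lemma 4 bounds its conditional mean. This proves (5).

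Next, $\tau((\Delta C)^2)=\|A'\|_2^2$, where $A'=R_1^TPR_1-R_2^TQR_2$. Let $A=J_1^TPJ_1-J_2^TQJ_2$. Then $\|A\|$ is bounded, $\mathbb E\|A'-A\|_1=O(\eta^{1/4})$, and
$$\|A'\|_2^2\ge\|A\|_2^2-2\|A\|\,\|A'-A\|_1 .$$
Finally,
$$\begin{aligned}\|A\|_2^2&=\operatorname{tr}P^2+\operatorname{tr}Q^2-2\tau(PL^TQL)\\&=\|QL-LP\|_2^2+\tau\big(P^2(I-L^TL)\big)+\tau\big(Q^2(I-LL^T)\big),\end{aligned}$$
which gives (6). $\square$

## III. Main Results

### A. Noiseless Equilibrium

Let $S=(S_1,S_2)$, with letters in $\mathbb R^m\times\mathbb R^m$. Each receiver has a noisy view of one half:
$$W_1=Z_G(S_1),\qquad W_2=Z_H(S_2),\qquad H\succ G .$$
Put $\Psi=(I+H)^{-1}$, and let $E_{k,l}$ be the error covariance of receiver $k$ on $S_l$. Consider the conditions
$$E_{1,1}=(I+G)^{-1},\qquad E_{2,2}=\Psi,\qquad \operatorname{tr}(GE_{1,2})\le\operatorname{tr}\big(G(I+G)^{-1}\big). \tag{7}$$
The first two say that the message does not help either receiver to estimate its own half. The third says that receiver 1 estimates the other half as well as its own.

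**Theorem 2.** *(a) In Setting-1, for every $B\succeq0$, the minimum of $\operatorname{tr}(BE_{2,1})$ over the points of $\mathcal E$ that satisfy (7) is*
$$q=\inf_{n,\ \Omega\text{ admissible}}\tau(B\Omega^T\Psi\Omega).$$

*(b) In Setting-1 with two receivers, $D_E^*$ is not lower semicomputable.*

*Proof.* **Achievability in (a).** Fix an admissible $\Omega$ and an integer $j\ge1$. Put $\nu=(2j^2+1)^m$ and $\ell=\nu j^8$. By repeating $\Omega$, we may assume that $\ell$ divides $n$.

The blocks $\Omega S_1$ and $S_2$ are independent and standard Gaussian. In each run of $\ell$ letters, the transmitter matches the letters of $\Omega S_1$ to those of $S_2$ with the least total squared distance. The matching is almost surely unique. The message is the resulting permutation $\pi$ of the time indices. By exchangeability, $\pi$ is uniform on its range given $S_1$, and also given $S_2$. So the first two conditions in (7) hold exactly.

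To bound the matching cost, round every coordinate to the nearest multiple of $1/j$ in $[-j,j]$. This gives $\nu$ cells, with mean squared error at most $4m/j^2$ per letter. Match letters within cells as far as possible. If the cells have probabilities $p_i$, the expected fraction left over is at most $\frac1{2\ell}\sum_i\sqrt{2\ell p_i}\le\sqrt{\nu/\ell}=j^{-4}$. Rounded letters are at squared distance at most $4mj^2$. The triangle inequality in $L^2$ now gives
$$\tfrac1n\mathbb E|S_2-\pi\Omega S_1|^2\le36m/j^2 .$$

Receiver 1 can estimate $S_2$ by $\pi\Omega\,\mathbb E\{S_1|W_1\}$. Receiver 2 can estimate $S_1$ by $\Omega^T\pi^{-1}\mathbb E\{S_2|W_2\}$. Here $\pi$ commutes with all $m\times m$ matrices, and $\Omega$ commutes with $G$. With $b=48m\operatorname{tr}(G+B)$, it follows that
$$\operatorname{tr}(GE_{1,2})\le\operatorname{tr}\big(G(I+G)^{-1}\big)+\frac bj,\qquad \operatorname{tr}(BE_{2,1})\le\tau(B\Omega^T\Psi\Omega)+\frac bj. \tag{8}$$
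Let $j\to\infty$, optimize over $\Omega$, and use the compactness of $\mathcal E$.

**Converse in (a).** Take a sequence of codes, indexed by $i$, whose error covariances converge to a point satisfying (7). Put
$$F_i(P,Q)=\tfrac1nI\big(S;Z_P(S_1),Z_Q(S_2)\,\big|\,M\big).$$
By Lemma 2 these functions are concave and uniformly Lipschitz. After passing to a subsequence, they converge pointwise to a concave function $F$.

*Step 1: the axes.* Let $0\preceq P\preceq G$. The matrix $\mathsf E(S_1|M,Z_P(S_1))$ is at most $(I+P)^{-1}$. By Lemma 3, its inverse is at most $E_{1,1}^{-1}-(G-P)$, which tends to $I+P$. Hence it converges to $(I+P)^{-1}$. Integrating the gradient along rays, and arguing likewise for $S_2$, gives
$$F(P,0)=\phi(P)\quad(P\preceq G),\qquad F(0,Q)=\phi(Q)\quad(Q\preceq H). \tag{9}$$
In particular, $\frac1nI(M;W_1)=\phi(G)-F_i(G,0)\to0$. Similarly, $\frac1nI(M;W_2)\to0$.

*Step 2: the diagonal.* Fix $0<t<1/2$. We show that
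$$F(tG,tG)\le\phi(2tG). \tag{10}$$
The tangent inequality at $(G,0)$ and conditions (7) give
$$F((1-t)G,tG)\le\phi(G). \tag{11}$$
Let $0\preceq\Delta\preceq G$ and let $h>0$ be small. The point $((1-t)G+h\Delta,\,tG)$ is the mixture of $(P_h,0)$ and $(0,Q_h)$ with weights $1-t+h$ and $t-h$, where
$$P_h=\frac{(1-t)G+h\Delta}{1-t+h}\preceq G,\qquad Q_h=\frac{tG}{t-h}\preceq H .$$
Both matrices equal $G+O(h)$, and their weighted mean is $G+h\Delta$. By concavity and (9),
$$F((1-t)G+h\Delta,tG)\ge\phi(G)+\tfrac h2\operatorname{tr}\big(\Delta(I+G)^{-1}\big)-O(h^2).$$

Put $e_i(s)=\mathsf E(S_1|M,Z_{sG}(S_1),Z_{tG}(S_2))$, and let $e^*$ be any limit point of $e_i(1-t)$. By the tangent inequality and (11), the left side of the last display is at most $\phi(G)+\frac h2\operatorname{tr}(\Delta e^*)$. Letting $h\to0$ and varying $\Delta$ shows that $e^*\succeq(I+G)^{-1}$.

Lemma 3 then gives $e_i(s)^{-1}\preceq I+(s+t)G+o(1)I$, uniformly for $0\le s\le1-t$. Therefore
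$$F((1-t)G,tG)-F(tG,tG)\ge\tfrac12\int_t^{1-t}\operatorname{tr}\big(G(I+(s+t)G)^{-1}\big)ds=\phi(G)-\phi(2tG).$$
Together with (11), this proves (10).

*Step 3: extracting a rotation.* Let $\Delta_0=\operatorname{diag}(G,-G)$. Apply (3) at $\Gamma=\operatorname{diag}(tG,tG)$ with the increments $\pm t\Delta_0$, and add:
$$2F_i(tG,tG)-F_i(2tG,0)-F_i(0,2tG)=\frac{t^2}2\int_{-1}^1(1-|s|)\,\mathbb E\,\tau\big((\Delta_0C_{\Gamma+st\Delta_0})^2\big)ds .$$
By (9) and (10), the limit of the left side is at most zero. So there are points of the segment at which the expected trace tends to zero.

Now let $t=t_i$ tend to zero sufficiently slowly. We obtain a Gaussian observation $Z$ of $S$ such that, with $V=(M,Z)$,
$$\tfrac1nI(S;Z|M)\le t_i\operatorname{tr}G\to0,\qquad \mathbb E\,\tau\big((\Delta_0\operatorname{Cov}(S|V))^2\big)\to0 .$$
By Step 1, $I(V;W_k)\le I(M;W_k)+I(S;Z|M)=o(n)$. Thus, given $V$, the block $S_1$ is $o(1)$-white at level $G$, and $S_2$ is $o(1)$-white at level $H$. Lemma 5 with $P=Q=G$ gives $\delta\to0$ and $\mathbb E\|GL-LG\|_2^2\to0$. Since the $g_u$ are distinct, the orthogonal matrix $\Omega=\Omega(V)$ of that lemma satisfies
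$$\tfrac1n\mathbb E|S_2-\Omega S_1|^2\to0,\qquad \mathbb E\operatorname{off}(\Omega)\to0. \tag{12}$$

*Step 4: the error of receiver 2.* Let $\beta=\|B\|$ and let $h>0$ be small. Define a linear map by
$$\Xi_0S=\big(\sqrt h\,B^{1/2}S_1,\ (H-h\beta I)^{1/2}S_2\big).$$
Define $\Xi_1$ in the same way, with $\Omega^TS_2$ in place of $S_1$. Since $Z$ and $\Xi_0S+N$ are independent given $(S,M)$,
$$nF_i(hB,H-h\beta I)\ge I(S;\Xi_0S+N|V).$$
Let $e=S-\mathbb E\{S|V,\Xi_0S+N\}$. The tangent inequality, the Cauchy–Schwarz inequality and (12) give
$$\begin{aligned}I(S;\Xi_1S+N|V)-I(S;\Xi_0S+N|V)&\le\tfrac12\mathbb E\{|\Xi_1e|^2-|\Xi_0e|^2\}\\&\le\tfrac12\big(\mathbb E|(\Xi_1-\Xi_0)S|^2\;\mathbb E|(\Xi_1+\Xi_0)S|^2\big)^{1/2}=o(n).\end{aligned}$$

The observation $\Xi_1S+N$ is equivalent to $Z_\Theta(S_2)$, where $\Theta=H-h\beta I+h\Omega B\Omega^T\preceq H$. By Lemma 4(b), its information per letter is
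$$\tfrac12\mathbb E\,\tau(\log(I+\Theta))+o(1)=\phi(H)+\tfrac h2\big(\mathbb E\,\tau(B\Omega^T\Psi\Omega)-\beta\operatorname{tr}\Psi\big)+O(h^2)+o(1).$$
By (12) and Lemma 1(a), $\mathbb E\,\tau(B\Omega^T\Psi\Omega)\ge q-o(1)$. Hence
$$F(hB,H-h\beta I)\ge\phi(H)+\tfrac h2(q-\beta\operatorname{tr}\Psi)-O(h^2).$$
On the other hand, the tangent inequality at $(0,H)$ bounds the left side by $\phi(H)+\frac h2(\operatorname{tr}(BE_{2,1})-\beta\operatorname{tr}\Psi)$. Letting $h\to0$ gives $\operatorname{tr}(BE_{2,1})\ge q$.

**Part (b).** Take a partition, rational symmetric $P,Q$, and a rational $c$. Choose a rational $G$ and a rational $a>\max(\|P\|,\|Q\|)$. Put $B=aI-P$ and $\Psi=\alpha(aI+Q)$, with a rational $\alpha>0$ so small that $H=\Psi^{-1}-I\succ G$. By (2), $q=q_0+\frac\alpha2d(P,Q)$ for an explicit rational $q_0$.

Define three affine functions on $\mathcal E$:
$$\begin{aligned}\psi_1&=\operatorname{tr}\big((I+G)^{-1}-E_{1,1}\big)+\operatorname{tr}(\Psi-E_{2,2}),\\ \psi_2&=\operatorname{tr}(GE_{1,2})-\operatorname{tr}\big(G(I+G)^{-1}\big),\\ \psi_3&=\operatorname{tr}(BE_{2,1})-q_0-\alpha c/2 .\end{aligned}$$
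Both matrices in $\psi_1$ are positive semidefinite, so (7) is equivalent to $\psi_1\le0$ and $\psi_2\le0$. By (a), $d(P,Q)>c$ if and only if the compact convex image of $\mathcal E$ under $(\psi_1,\psi_2,\psi_3)$ misses the closed negative orthant. By strict separation, this holds if and only if
$$\min_{\mathcal E}\,(\lambda_1\psi_1+\lambda_2\psi_2+\lambda_3\psi_3)>0\quad\text{for some rational }\lambda_1,\lambda_2,\lambda_3\ge0. \tag{13}$$
By (1), each such minimum is the equilibrium cost of an explicit game, minus an explicit rational constant. If $D_E^*$ were lower semicomputable, searching over the $\lambda_k$ would make $d$ lower semicomputable. This contradicts Lemma 1(b). $\square$

**Remark 1.** *The optimality of linear disclosure in [1], [4] fails here already for $m=1$. If $M$ is jointly Gaussian with $S$, then $C=\operatorname{Cov}(S|M)\preceq I$. If also $\psi_1\to0$, Step 1 and Lemma 4 give $\|C-I\|_1\to0$, and hence $E_{1,2}\to I$. So the closed convex set reached by linear Gaussian codes contains no point satisfying (7). By separation, there is a game in which these codes stay bounded away from the optimum at all block lengths.*

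**Remark 2.** *The matching $\pi$ acts as a one-time pad: it is independent of each half but ties the two together. Messages that are orderings also appear in comparative cheap talk [24]. Conditioning on a weak Gaussian observation, as in Step 3, is an idea familiar from stochastic localization [25].*

### B. Compression

The block length of a good $\Omega$ is not controlled in the proof above. The rate of the matching code, however, does not depend on it.

**Theorem 3.** *In Setting-2 with two receivers, $D_E^*$ is not lower semicomputable.*

*Proof.* Use the games in the proof of Theorem 2(b). For each $j$, let $\mathcal E_j\subseteq\mathcal E$ be the region at rate $R=\ell=(2j^2+1)^mj^8$. The matching code has rate at most $\log\ell\le R$ for every $\Omega$. If $d(P,Q)\le c$, then (8) gives
$$\min_{\mathcal E_j}\,(\lambda_1\psi_1+\lambda_2\psi_2+\lambda_3\psi_3)\le(\lambda_2+\lambda_3)\,b/j$$
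for all $j$ and all $\lambda_k\ge0$. If $d(P,Q)>c$, then (13) shows that this inequality fails for some rational $\lambda_k$ and all large $j$. A search over these parameters again contradicts Lemma 1(b). $\square$

### C. Equilibrium with Noisy Channel

Over a noisy channel, neither side information nor a conflict of interest is needed. Let $X=S$ have letters in $\mathbb R^m$, and let $\theta_k=0$ and $\Gamma_k=0$.

Take a partition and rational symmetric $P,Q$. Choose $G$ so that $\Lambda=G(I+G)^{-1}$ has a rational square root. For a rational $\epsilon>0$, put
$$B=I+\epsilon P,\qquad H=I+\epsilon Q,\qquad t=\epsilon^{12}.$$
We only consider $\epsilon$ for which $B,H\succeq I/2$ and $2tH\preceq G$. The channel is given by
$$P_T=\operatorname{tr}\Lambda,\qquad H_1=I+G,\qquad H_2=t\Lambda^{-1/2}H\Lambda^{-1/2}.$$
In terms of $\xi=\Lambda^{-1/2}U$, it is the degraded channel
$$Y_1=Z_G(\xi),\qquad Y_2=Z_{tH}(\xi),\qquad \mathbb E\,\xi^T\Lambda\xi\le n\operatorname{tr}\Lambda .$$
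The two distortions are $D_1=\operatorname{tr}((I+G)E_1)$ and $D_2=\operatorname{tr}(BE_2)$. Put $D_0=\operatorname{tr}B-\frac t2\operatorname{tr}(B^2+H^2)$ and $d=d(P,Q)$.

**Theorem 4.** *(a) The least value of $D_1$ is $m$. The least value $D_2^\circ$ of $D_2$ over the points of $\mathcal E$ with $D_1=m$ satisfies*
$$D_0+\frac{t\epsilon^2}2\big(d-O(\sqrt\epsilon)\big)\le D_2^\circ\le D_0+\frac{t\epsilon^2}2\,d+t^2\operatorname{tr}B\operatorname{tr}H^2. \tag{14}$$
*The upper bound holds for every $\epsilon$ as above. The lower bound holds as $\epsilon\to0$, with a constant depending only on $G$, $P$ and $Q$.*

*(b) In Setting-3 with two receivers, $D_E^*$ is not lower semicomputable, even for degraded channels with no side information and $\theta_1=\theta_2=0$.*

*Proof.* **Achievability.** Send $\xi=\Omega S$ with $\Omega$ admissible. The power constraint holds, $D_1=m$, and $D_2=\tau(B\Omega^T(I+tH)^{-1}\Omega)$. The upper bound follows from $(I+tH)^{-1}\preceq I-tH+t^2H^2$ and
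$$2\tau(B\Omega^TH\Omega)=\operatorname{tr}(B^2+H^2)-\epsilon^2\|Q\Omega-\Omega P\|_2^2 .$$

**Converse.** *Step 1: the channel input is nearly white.* For every code, $I(\xi;Y_1)\ge I(S;Y_1)\ge-\frac n2\log\det E_1$. Use (4) with $\Theta=G$ and constant $V$. Its middle term is nonpositive by the power constraint, so
$$\tfrac1n\mathsf D\big(P_{Y_1}\|\mathcal N(0,I+G)\big)\le\tfrac12\log\det\big((I+G)E_1\big)\le\tfrac12(D_1-m). \tag{15}$$
In particular, $D_1\ge m$.

*Step 2: a curvature bound.* Take a code with $D_1\le m+t$, and let $s\in[0,1]$. Put
$$V=\big(Z_{stB}(S),\,Z_{(1-s)tH}(\xi)\big),\qquad \Delta=\operatorname{diag}(B,-H),$$
and $\Phi(s)=\mathbb E\,\tau\big((\Delta\operatorname{Cov}((S,\xi)|V))^2\big)$. We claim that, uniformly in $s$ and in the code,
$$\Phi(s)\ge\epsilon^2\big(d-O(\sqrt\epsilon)\big). \tag{16}$$

The power constraint gives $I(S,\xi;V)=O(nt)$. With (15), this shows that $S$ and $\xi$ are $O(t)$-white at level $G$ given $V$. Apply Lemma 5 with $\xi_1=S$ and $\xi_2=\xi$. Since $HL-LB=\epsilon(QL-LP)$,
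$$\Phi(s)\ge\epsilon^2\,\mathbb E\|QL-LP\|_2^2+\delta/4-O(\epsilon^3). \tag{17}$$
If $\delta\ge4\epsilon^2d$, then (16) follows. Otherwise $\delta=O(\epsilon^2)$, and (5) gives $\mathbb E|\xi-\Omega S|^2=O(n\epsilon^2)$. We show that $\Omega$ is then nearly admissible.

Given $V$, let $\mathbb Q_V$ be the law of $(S',G^{1/2}\Omega S'+N)$, where $S'$ is standard Gaussian. The chain rule and the convexity of relative entropy give
$$\mathbb E\,\mathsf D(P_{S,Y_1|V}\|\mathbb Q_V)\le I(S;V)+\tfrac12\mathbb E|\xi-\Omega S|_G^2=O(n\epsilon^2).$$
By the chain rule in the other order, the same bound holds for the conditional laws of the source given the output. Under $\mathbb Q_V$, this conditional law is Gaussian with covariance $\Omega^T(I+G)^{-1}\Omega$. Lemma 4(a) therefore yields
$$\mathbb E\big\|\operatorname{Cov}(S|Y_1,V)-\Omega^T(I+G)^{-1}\Omega\big\|_1=O(\epsilon).$$
Giving $V$ to receiver 1 cannot increase its distortion. With $x_{uv}=(1+g_v)/(1+g_u)$, we obtain
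$$m+t\ge D_1\ge\mathbb E\sum_{u,v}x_{uv}\|\Omega_{uv}\|_2^2-O(\epsilon).$$

Since $\Omega$ is orthogonal, the $u$th row sum and the $u$th column sum of the array $\|\Omega_{uv}\|_2^2$ both equal the size of group $u$. Hence its total is $m$, and $\sum_{u,v}\|\Omega_{uv}\|_2^2\log x_{uv}=0$. It follows that
$$\mathbb E\sum_{u,v}(x_{uv}-1-\log x_{uv})\|\Omega_{uv}\|_2^2=O(\epsilon).$$
The coefficients vanish for $u=v$ and are positive otherwise, so $\mathbb E\operatorname{off}(\Omega)=O(\epsilon)$. By Lemma 1(a) and (5), there is an admissible $\Omega'$ with $\mathbb E\|L-\Omega'\|_2=O(\sqrt\epsilon)$. Thus $\mathbb E\|QL-LP\|_2^2\ge d-O(\sqrt\epsilon)$, and (17) gives (16).

*Step 3: the error of receiver 2.* Apply (3) to the vector $(S,\xi)$, with no conditioning, at $\Gamma=\operatorname{diag}(0,tH)$ and with increment $t\Delta$. The other endpoint observes only the Gaussian block $S$, so its information per letter is $\phi(tB)$. Rearranging gives the exact identity
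$$D_2=\frac2t\Big(\phi(tB)-\tfrac1nI(\xi;Y_2)\Big)+\operatorname{tr}\big(H\,\mathsf E(\xi|Y_2)\big)+t\int_0^1(1-s)\Phi(s)\,ds. \tag{18}$$

Now fix $\epsilon$ and take codes with $D_1\to m$ and $D_2\to D_2^\circ$. By (15) and Lemma 4(b), the concave functions $r\mapsto\frac1nI(\xi;Z_{rH}(\xi))$ converge to $\phi(rH)$ on $[0,2t]$. Their derivatives at the interior point $t$ therefore converge too. So the first two terms of (18) tend to
$$\frac2t\big(\phi(tB)-\phi(tH)\big)+\operatorname{tr}\big(H(I+tH)^{-1}\big)=D_0+O(t^2).$$
With (16), this proves the lower bound in (14).

**Part (b).** The game with $B_1=\lambda(I+G)$ and $B_2=B$ has cost $D_E=\lambda D_1+D_2$. By compactness, $D_E^*-\lambda m$ increases to $D_2^\circ$ as $\lambda\to\infty$. By (14), $d>c$ if and only if
$$D_E^*>\lambda m+D_0+\frac{t\epsilon^2}2\,c+t^2\operatorname{tr}B\operatorname{tr}H^2$$
for some rational $\epsilon$ as above and some integer $\lambda\ge1$. All data in this inequality are rational. Lemma 1(b) completes the proof. $\square$

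**Corollary 1.** *The following hold for each class of games in Theorems 2–4.*

1. *No algorithm returns, for every game, a number within $1$ of $D_E^*$.*
2. *For every algorithm that lists valid lower bounds on $D_E^*$, there is a game for which their supremum is strictly less than $D_E^*$.*
3. *Every family of codes whose best cost can be computed to arbitrary accuracy from the data is strictly suboptimal for some game.*

*Proof.* Multiplying all the $B_k$ by an integer multiplies $D_E^*$ by that integer. So an algorithm as in the first statement would compute $D_E^*$ to arbitrary accuracy. The failure of any of the three statements would thus make $D_E^*$ lower semicomputable. $\square$

**Remark 3.** *In Theorem 4, $D_E^*$ is the least weighted sum of the two distortions in the ordinary source broadcast problem. So the distortion region is uncomputable, although the capacity region of the same channel is known [13].*

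## IV. Impact of Ordered Side Information

In Theorems 2 and 3, neither receiver's side information is better than the other's. In Theorem 4, the receivers have different channels. We now show that a formula exists when both features are removed.

Consider $K\ge1$ receivers with $\Delta_k=\Gamma_{k+1}-\Gamma_k\succ0$ for $k<K$, and put $\Sigma_k=(I+\Gamma_k)^{-1}$. Let $\mathcal C=\infty$ in Setting-1 and $\mathcal C=R$ in Setting-2. In Setting-3, assume $H_1=\dots=H_K$ and let $\mathcal C$ be the channel capacity. Define
$$\rho(E)=\frac12\log\frac{\det\Sigma_1}{\det E_K}-\frac12\sum_{k<K}\log\det(I+\Delta_kE_k).$$

**Theorem 5.** *The region $\mathcal E$ is the closure of the set of positive definite tuples with*
$$E_1\preceq\Sigma_1,\qquad E_{k+1}\preceq(E_k^{-1}+\Delta_k)^{-1}\quad(k<K),\qquad \rho(E)\le\mathcal C. \tag{19}$$
*Hence $D_E^*$ is the value of a finite-dimensional convex program.*

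*Proof.* The map $E\mapsto(E^{-1}+\Delta)^{-1}$ is matrix concave and $\rho$ is convex, so (19) defines a convex set. Also, $\rho$ is strictly decreasing in each $E_k$ and vanishes at $(\Sigma_k)$.

For the converse, time sharing with silence lets us assume that the $E_k$ are nonsingular. Each $E_k$ depends only on the joint law of $S$ and receiver $k$'s observations. So we may give all receivers the same output $Y$ (or message), and take $W_{k+1}=(W_k,Z_{\Delta_k}(S))$. The matrix inequalities in (19) follow from conditioning and Lemma 3. Moreover,
$$n\mathcal C\ge I(S;Y)\ge I(S;Y|W_1)=\sum_{k<K}I(Z_{\Delta_k}(S);Y|W_k)+I(S;Y|W_K).$$
By the Gaussian entropy bound, the right side is at least
$$\frac n2\sum_{k<K}\log\frac{\det(I+\Delta_k\Sigma_k)}{\det(I+\Delta_kE_k)}+\frac n2\log\frac{\det\Sigma_K}{\det E_K}=n\rho(E).$$

For achievability, the case $\mathcal C=0$ allows only $(\Sigma_k)$. Otherwise, mixing with $(\Sigma_k)$ lets us assume $\rho(E)<\mathcal C$. By (19), the matrices $J_0=0$ and $J_k=E_k^{-1}-\Sigma_k^{-1}$ are nondecreasing. Define single-letter variables $V_k=Z_{J_k-J_{k-1}}(S)$. Then
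$$\operatorname{Cov}(S|V_1,\dots,V_k,W_k)=E_k,\qquad \sum_kI(S;V_k|V_1,\dots,V_{k-1},W_k)=\rho(E).$$
The Heegard–Berger theorem for degraded side information [26], extended to Gaussian variables by the usual quantization, gives codes of rate $\rho(E)+o(1)$ with error covariances at most $E_k+o(1)I$. In Setting-3, send the index with a reliable channel code.

It remains to check that the receivers cannot learn more than intended. Let $E'$ be a limit point of their true error covariances. Then $E'_k\preceq E_k$ for all $k$. Since $I(S;Y)\le n\rho(E)+o(n)$, the converse argument gives $\rho(E')\le\rho(E)$. Strict monotonicity forces $E'=E$. $\square$

## V. Discussion

This paper has asked whether the limits of Q-G strategic communication extend to vector sources and several receivers in a computable form. The findings are:

- With one receiver, or with a shared channel and strictly ordered side information, the equilibrium cost is given by a convex program.
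- With two receivers, the cost is uncomputable in all three settings. In the noiseless setting, the cause is the transmitter's wish to keep each receiver ignorant of part of the source.
- Over a Gaussian broadcast channel, optimality at the strong receiver has the same effect, and the classical distortion region is uncomputable.

In our reductions the dimension grows with the Turing machine, and the transmitter has different biases or weights toward the two receivers. The results therefore do not settle problems of fixed dimension, such as scalar broadcast with bandwidth mismatch [10]. They also leave open the case of a single receiver and a single bias when the transmitter is uncertain only about the quality of the side information.
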